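\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\symm}{\mathfrak{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZZ}{\mathcal{Z}}
\newcommand{\YYY}{\mathcal{Y}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Moments and limit laws for long patterns by cycle type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count occurrences of a pattern of growing length $k$ in a random permutation of size $n$. On conjugacy classes with few fixed points and two-cycles, the count is asymptotically normal for every pattern when $k=o(n^{2/5})$, and for almost every pattern when $k=o(n^{1/2})$. The same holds for uniform permutations, where both exponents are optimal.

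When $k$ has order $n^{2/5}$, the normalized number of increasing subsequences converges, with all moments, to the solution of a stochastic heat equation. Fixed points become a potential at the origin, two-cycles correlate the noise with its mirror image, and longer cycles have no effect. For uniform permutations the logarithm of the limit is given by the KPZ equation. We also settle Pinsky's problem on the law of large numbers for increasing subsequences. Finally, for almost every pattern of length $c\sqrt n$ with $c<\sqrt2$, the count in a uniform permutation has a second limit law, given by a polymer with two time parameters.
\end{abstract}

\maketitle

\section{Introduction}

Pattern counts describe a permutation as a word, while cycle type describes it as a group element. For patterns of fixed length, the interaction of the two is well understood: the count is asymptotically normal on conjugacy classes, and the limit detects only fixed points and two-cycles. Here we let the length of the pattern grow like a power of the size of the permutation. We find where normality breaks down and identify laws that replace it.

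Let $K_\lambda\subseteq\symm_n$ be the conjugacy class of cycle type $\lambda$, and let $m_i$ be the number of parts of $\lambda$ equal to $i$. We write $\PP_\lambda$ and $\EE_\lambda$ for the uniform measure on $K_\lambda$ and its expectation. For $\sigma\in\symm_k$, let $N_\sigma(\pi)$ count the subsequences of $\pi$ ordered like $\sigma$, and put
\[
W_\sigma=k!\binom nk^{-1}N_\sigma .
\]
This has mean one under the uniform measure on $\symm_n$. Throughout, $k$, $\sigma$ and $\lambda$ depend on $n$, and $k\to\infty$.

Our main result concerns the increasing pattern. Consider the stochastic heat equation
\begin{equation}\label{eq:she}
\partial_tZ=\tfrac12\partial_u^2Z+\gamma\,\delta_0(u)Z+\theta Z\xi,\qquad Z(0,\cdot)=\delta_0,
\end{equation}
where $\xi$ is Gaussian noise with covariance $\delta_0(t-t')[\delta_0(u-u')+\beta\delta_0(u+u')]$. Let $\ZZZ=\sqrt{2\pi}\,Z(1,0)$. An explicit series for $\ZZZ$ is given in~\eqref{eq:limits}. Let $B^1,B^2,\dots$ be independent standard Brownian bridges, and let $L(X)=\int_0^1\delta_0(X_t)\,dt$ denote local time at zero.

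\begin{theorem}\label{t:kpz}
Suppose that
\[
\frac{k^{5/2}}{\sqrt2\,n}\to\theta^2\in(0,\infty),\qquad
\frac{m_1k^{3/2}}{\sqrt2\,n}\to\gamma\in[0,\infty),\qquad
\frac{2m_2}{n}\to\beta\in[0,1].
\]
Then $W=W_{12\cdots k}$ converges in distribution to $\ZZZ$ under $\PP_\lambda$. For every $d\ge1$,
\begin{equation}\label{eq:moments}
\EE_\lambda[W^d]\to\EE[\ZZZ^d]=\EE\exp\Big(\gamma\sum_{a\le d}L(B^a)+\theta^2\sum_{a<b\le d}\big[L(B^a-B^b)+\beta L(B^a+B^b)\big]\Big).
\end{equation}
\end{theorem}

No assumption is made on cycles of length three or more. When $\beta=\gamma=0$, the variable $\log\ZZZ$ is, up to an additive constant, the narrow wedge solution of the KPZ equation at time $T=\theta^4$. Amir, Corwin and Quastel computed its law and showed that $(\log\ZZZ+T/24)/(T/2)^{1/3}$ tends to the GUE Tracy--Widom law as $T\to\infty$~\cite{ACQ}. Theorem~\ref{t:kpz} therefore connects the normal law for pattern counts to the law that governs longest increasing subsequences~\cite{BDJ}. For involutions we have $\beta=1$, and~\eqref{eq:she} becomes the half-line equation with Robin boundary condition~\cite{CS}.

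Pinsky proved that $W_{12\cdots k}\to1$ in probability for uniform permutations when $k=o(n^{2/5})$~\cite{P1}. He later showed that this fails when $k/n^{4/9}$ is unbounded, leaving open the existence and value of a critical exponent~\cite{P2}. We determine the exact threshold.

\begin{corollary}\label{c:pinsky}
For uniform permutations, $W_{12\cdots k}\to1$ in probability if and only if $k=o(n^{2/5})$. If $k^{5/2}/(\sqrt2\,n)\to\theta^2\in(0,\infty)$, then $W_{12\cdots k}$ converges in distribution to $\ZZZ$ with $\beta=\gamma=0$. If $k/n^{2/5}\to\infty$, then $W_{12\cdots k}\to0$ in probability.
\end{corollary}

We next turn to general patterns. Let $b_i$ be the density of the $i$th smallest of $k$ independent uniform points of $[0,1]$. Define
\begin{equation}\label{eq:v}
\rho(x,y)=\sum_{i=1}^kb_i(x)b_{\sigma(i)}(y),\qquad g=\rho-k,\qquad
v=\frac1n\Big(\|g\|^2+\frac{2m_2}{n}\langle g,g^\top\rangle\Big),
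\end{equation}
where $g^\top(x,y)=g(y,x)$ and the norm is that of $L^2([0,1]^2)$. A statement holds for \emph{almost every} pattern if it holds for all choices of $\sigma$ from suitable subsets of $\symm_k$ of size $(1-o(1))k!$.

\begin{theorem}\label{t:clt}
Under $\PP_\lambda$, the variable $(W_\sigma-1)/\sqrt v$ converges to a standard normal, and $v\to0$, in each of the following cases:
\begin{enumerate}
\item[(a)] $k=o(n^{2/5})$, $km_1=o(n^{1/2})$, $k^2m_2=o(n^{3/2})$, and $\sigma$ is arbitrary;
\item[(b)] $k=o(n^{2/5})$, $m_1=O(n^{2/5})$, and $\sigma=12\cdots k$;
\item[(c)] $k=o(n^{1/2})$, $m_1=o(n^{1/2})$, and almost every $\sigma$.
\end{enumerate}
The same holds for uniform permutations, with $m_1$ and $m_2$ replaced by $0$.
\end{theorem}

For fixed $k$, the moments of pattern counts were studied by Zeilberger~\cite{Ze}, and on conjugacy classes by Gaetz and Ryba~\cite{GR}. Hamaker and Rhoades extended these results to all regular statistics, and showed that the limiting mean depends only on $m_1$ and the limiting variance only on $m_1$ and $m_2$~\cite{HR}. They observe that their estimates reach sizes $O(\log n/\log\log n)$, and they ask about higher moments and non-normal limits. Their paper is our starting point. Asymptotic normality for fixed $k$ is due to B\'ona, to Janson, Nakamura and Zeilberger, and to Hofer in the uniform case~\cite{Bo,JNZ,Ho}, and to F\'eray and Kammoun and to Dubach on conjugacy classes~\cite{FK,Du}. We know of no earlier central limit theorem for general classical patterns of polynomial length.

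Since $\ZZZ$ is nonnegative and not constant, it is not normal, so the exponent $2/5$ in Theorem~\ref{t:clt} is optimal. For uniform permutations the exponent $1/2$ is optimal too: no pattern count is concentrated once $k$ has order $\sqrt n$ (Proposition~\ref{p:sharp}). At that scale a different limit appears. Let $\YYY_c$ be the average, over two independent bridges, of the Wick exponential of $c\iint\zeta(s,B^1_s,t,B^2_t)\,ds\,dt$, where $\zeta$ is white noise in four variables. It too is defined precisely in~\eqref{eq:limits}.

\begin{theorem}\label{t:typical}
Suppose $k/\sqrt n\to c\in(0,\sqrt2)$. For uniform permutations and almost every $\sigma$, the variable $W_\sigma$ converges in distribution to $\YYY_c$. The limit is almost surely positive, has mean one, and satisfies
\[
\EE[\YYY_c^2]=\sum_{r\ge0}\frac{\Gamma(1+r/2)^2}{r!}\,c^{2r}.
\]
\end{theorem}

The radius of convergence of this series is $\sqrt2$. By positivity, for fixed $\kappa>1/2$ a uniform permutation of size $\lceil\kappa k^2\rceil$ contains almost all patterns of length $k$ with high probability. He and Kwan proved this with $\kappa=20$ in their work on Alon's superpattern conjecture~\cite{HK}.

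Our main tool is a bound on all moments that holds uniformly in the cycle type. It sums the expansion of~\cite{HR} into partial permutations by comparing it with one random shuffle. Several other ideas are borrowed. We use Dubach's planar model of a conjugacy class~\cite{Du}, and Pinsky's view of $W$ as the density of a measure with a planted subsequence~\cite{P2}. The heat equation arises as it does for directed polymers at intermediate disorder~\cite{AKQ,CSZ}. To identify limits we adapt small subgraph conditioning~\cite{RW,Ja}, together with the description of multiplicative chaos by random shifts~\cite{Sh}.

\subsection*{Organization}
Section~\ref{s:background} collects background and defines the limits. Section~\ref{s:moments} bounds the moments and computes their limits for the increasing pattern. Section~\ref{s:overlap} estimates overlaps between two occurrences of a general pattern. The limit theorems are proved in Section~\ref{s:asymptotic}, and Section~\ref{s:final} lists open problems.

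\section{Background}\label{s:background}

We write $\eps=k^2/n$ and $(k)_j=k(k-1)\cdots(k-j+1)$, and often use $(k)_j\ge(k/e)^j$ for $j\le k$. The letter $C$ denotes a constant independent of $n$, $k$, $\sigma$ and $\lambda$.

\subsection{Partial Permutations and Point Sets}

A partial permutation $(I,J)$ is a bijection between two subsets of $[n]$. Its graph, on the union of these subsets, consists of directed paths and cycles. Let $1_{IJ}(\pi)$ indicate that $\pi$ extends it, and fix $\tau\in K_\lambda$. If the graph has $m$ vertices, then $(n)_m\EE_\lambda[1_{IJ}]$ counts its embeddings in the graph of $\tau$~\cite[\S3]{HR}. An embedding is determined by the image of one vertex from each component. So if there are $p$ paths and $c_\ell$ cycles of length $\ell$, then
\begin{equation}\label{eq:embed}
(n)_m\,\EE_\lambda[1_{IJ}]\le n^p\prod_\ell(\ell m_\ell)^{c_\ell}.
\end{equation}

Let $U_1,\dots,U_n$ be independent and uniform on $[0,1]$, and put $z_i=(U_i,U_{\tau(i)})$. The permutation formed by these points is a uniform conjugate of $\tau$, so it has law $\PP_\lambda$~\cite{Du}. For uniform permutations we take the $z_i$ to be independent and uniform on the square. For a $k$-set $S\subseteq[n]$, let $F_S$ equal $k!$ if the points $z_S=(z_i)_{i\in S}$ form the pattern $\sigma$, and $0$ otherwise. Then $W_\sigma$ is the average of the $F_S$.

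Call $S$ \emph{free} if $S\cap\tau(S)=\varnothing$. Call it \emph{separated} if it contains no fixed point and the sets $\{\tau^{-1}(i),i,\tau(i)\}$, for $i\in S$, are pairwise disjoint. Separated sets are free, and all but a proportion $O(\eps+km_1/n)$ of $k$-sets are separated.

For free $S$, the points $z_S$ are independent and uniform, so $\EE[F_S]=1$. Under the measure $F_S\,d\PP$ they are a random labelling of the \emph{planted copy} $\{(X_i,Y_{\sigma(i)})\}_{i\le k}$, where $X_1<\dots<X_k$ and $Y_1<\dots<Y_k$ are independent sets of uniform order statistics. Let $b_{i_1\dots i_r}$ be the density of $(X_{i_1},\dots,X_{i_r})$, and define
\[
\rho_r=\sum_{i_1,\dots,i_r\text{ distinct}}b_{i_1\dots i_r}(x_1,\dots,x_r)\,b_{\sigma(i_1)\dots\sigma(i_r)}(y_1,\dots,y_r).
\]
If $r$ points of $z_S$ are held fixed and the others are independent and uniform, the mean of $F_S$ is $\rho_r/(k)_r$. Note that $\rho_1=\rho$. Since $\sum_ib_i=k$, we have $0\le\rho\le k^2$, and $g$ integrates to zero in each variable separately.

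\subsection{Probability}

We use the following consequence of Stein's method~\cite[\S3.2]{Ro}. Consider sums of centered variables having a dependency graph of bounded degree. If the summands are uniformly $o(1)$, their variances add up to $O(1)$, and the variance of the sum tends to $s^2$, then the sum converges to $\mathcal N(0,s^2)$. We call this the \emph{dependency graph theorem}.

A \emph{shuffle} of several chains is a linear order on their union that extends each chain. A uniform shuffle of two chains of length $k$ is a simple random walk bridge of length $2k$.

\begin{lemma}\label{l:local}
Fix $h$. Let $\Lambda$ count the times at which such a bridge, or the difference of two independent ones, lies in $[-h,h]$. Then $\sup_k\EE\, e^{t\Lambda/\sqrt k}<\infty$ for all $t>0$.
\end{lemma}

\begin{proof}
Each half of a bridge, read from its endpoint, has bounded density with respect to simple random walk. By Cauchy--Schwarz it suffices to treat unconditioned walks of length $k$. For these, visits at times $t_1<\dots<t_r$ have probability at most $C^r\prod_s(t_s-t_{s-1})^{-1/2}$, where $t_0=0$. Hence $\EE\binom\Lambda r\le C^rk^{r/2}/\Gamma(1+r/2)$. Multiply by $(e^{t/\sqrt k}-1)^r$ and sum.
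\end{proof}

Let $\psi_r((t_1,u_1),\dots,(t_r,u_r))$ be the density of $(B_{t_1},\dots,B_{t_r})$ at $(u_1,\dots,u_r)$, where $B$ is a Brownian bridge. By Kac's moment formula, mixed moments of the $L(B^a)$ and $L(B^a\pm B^b)$ are computed by integrating the corresponding delta functions against these densities. Each of these local times is a multiple of a Rayleigh variable, and so has all exponential moments. In particular,
\[
\|\psi_r\|^2=\EE[L(B^1-B^2)^r]=\Gamma(1+r/2).
\]
Define $\psi_r^\gamma$ in the same way as $\psi_r$, with the law of $B$ multiplied by $e^{\gamma L(B)}$.

For $\phi\in L^2([0,1]\times\RR)$, put $\check\phi(t,u)=\phi(t,-u)$. The noise $\xi$ is the centered Gaussian family with $\EE[\xi(\phi)\xi(\phi')]=\langle\phi+\beta\check\phi,\phi'\rangle$. Let $\zeta$ be white noise on $([0,1]\times\RR)^2$. Writing $I_r$ for multiple Wiener--It\^o integrals and taking $\theta>0$, we define
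\begin{equation}\label{eq:limits}
\ZZZ=\sum_{r\ge0}\frac{\theta^r}{r!}I_r^\xi(\psi_r^\gamma),\qquad
\YYY_c=\sum_{r\ge0}\frac{c^r}{r!}I_r^\zeta(\psi_r\otimes\psi_r).
\end{equation}
The first series is the usual chaos expansion of the solution of~\eqref{eq:she}. By the It\^o isometry, $\EE[\ZZZ^2]$ is the last expression in~\eqref{eq:moments} with $d=2$, and $\EE[\YYY_c^2]$ is the series in Theorem~\ref{t:typical}. So both series converge in $L^2$, the second when $c<\sqrt2$. For bounded test functions of compact support, Gaussian integration by parts gives
\begin{align}
\EE[\ZZZ e^{\ii\xi(\phi)}]&=\EE[e^{\ii\xi(\phi)}]\;\EE\exp\Big(\gamma L(B)+\ii\theta\int_0^1(\phi+\beta\check\phi)(t,B_t)\,dt\Big),\label{eq:shiftZ}\\
\EE[\YYY_ce^{\ii\zeta(\phi)}]&=\EE[e^{\ii\zeta(\phi)}]\;\EE\exp\Big(\ii c\iint\phi(s,B^1_s,t,B^2_t)\,ds\,dt\Big).\label{eq:shiftY}
\end{align}

The moments in~\eqref{eq:moments} grow too quickly for Carleman's criterion, so we use the following lemma in its place.

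\begin{lemma}\label{l:criterion}
Let $\xi$ be one of these two noises, let $\DDD$ be a dense subspace of test functions, and let $Z$ be a square integrable function of $\xi$. Let $W_n$ and $\xi_n(\phi)$ be real random variables, with $\xi_n$ linear in $\phi\in\DDD$. Suppose that, for all $\phi\in\DDD$,
\[
\xi_n(\phi)\xrightarrow{d}\xi(\phi),\qquad \EE[W_ne^{\ii\xi_n(\phi)}]\to\EE[Ze^{\ii\xi(\phi)}],\qquad\limsup\EE[W_n^2]\le\EE[Z^2].
\]
Then $\limsup\|W_n-T(\xi_n)\|_2\le\|Z-T(\xi)\|_2$ for every real trigonometric polynomial $T(\xi)$ in finitely many $\xi(\phi)$. In particular $W_n\to Z$ in distribution.
\end{lemma}

\begin{proof}
Expanding the square gives the inequality. Such polynomials are dense among the square integrable functions of $\xi$, and $T(\xi_n)\to T(\xi)$ in distribution.
\end{proof}

\section{Moments for Long Patterns by Cycle Type}\label{s:moments}

In this section $d$ is fixed and $\eps\to0$. We first bound $\EE_\lambda[W_\sigma^d]$ for any pattern, and then find its limit for the increasing pattern.

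\subsection{A Bound for All Moments}

Take $2d$ chains of symbols $x^a_1<\dots<x^a_k$ and $y^a_1<\dots<y^a_k$, for $a\in[d]$. Draw the \emph{arrows} $x^a_i\to y^a_{\sigma(i)}$, and say that they belong to \emph{copy} $a$. A $d$-tuple of occurrences of $\sigma$ assigns a position to each $x^a_i$ and a value to each $y^a_i$. The relative order of these numbers, ties included, is its \emph{diagram}. If a diagram has $m$ blocks of tied symbols, its arrows induce a partial permutation $(I,J)$ with $m$ vertices, and it contributes $\binom nm\EE_\lambda[1_{IJ}]$ to $\EE_\lambda[N_\sigma^d]$.

Put $\eta=2dk/n$. We record the ties of a diagram by a set of weighted \emph{features}.
\begin{itemize}
\item If an arrow induces the same edge as an arrow of an earlier copy, pair it with the earliest such arrow. This pair is a \emph{repeat}, of weight $n\eta^2$. Then set the later arrow aside.
\item Two remaining arrows that are consecutive in a path form a \emph{link}, of weight $\eta$.
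\item Remaining arrows that form a cycle of length $\ell$ are an \emph{$\ell$-cycle}, of weight $\ell m_\ell\eta^\ell$. A $1$-cycle is a \emph{loop}.
\end{itemize}
We consider only features that occur in some diagram. Let $w$ be a uniform shuffle of all $2d$ chains. Two symbols are \emph{close} if their distance in $w$ is less than $2d$. A feature is \emph{available} if every pair of symbols that it ties is close. Let $H=H(w)$ be the total weight of the available features.

\begin{proposition}\label{p:features}
Let $\mathcal A$ be a family of sets of features. The diagrams whose feature set lies in $\mathcal A$ contribute to $\EE_\lambda[W_\sigma^d]$ at most
\[
C\;\EE_w\sum_{A\in\mathcal A}\ \prod_{\varphi\in A}\operatorname{weight}(\varphi)\,1[\varphi\text{ is available}].
\]
In particular $\EE_\lambda[W_\sigma^d]\le C\,\EE[e^H]$. Diagrams with at least one feature contribute at most $C\,\EE[He^H]$, and those with more than $R$ features contribute at most $C2^{-R}\,\EE[e^{2H}]$.
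\end{proposition}

\begin{proof}
Suppose a diagram has $s$ repeats, $t$ links and $c_\ell$ cycles of length $\ell$. Put $j=t+\sum_\ell\ell c_\ell$. Its partial permutation has $m=2dk-2s-j$ vertices and $dk-s-j$ paths. By~\eqref{eq:embed} and the inequality $1/m!\le(2dk)^{2s+j}/(2dk)!$,
\[
\binom nm\EE_\lambda[1_{IJ}]\le\frac{n^{dk}}{(2dk)!}\,(n\eta^2)^s\,\eta^t\prod_\ell(\ell m_\ell\eta^\ell)^{c_\ell}.
\]
Break the ties arbitrarily to obtain a shuffle. A block has at most one symbol from each chain, so all features of the diagram are available in this shuffle. The features determine the blocks and the shuffle determines their order, so distinct diagrams give distinct pairs (shuffle, feature set). There are $(2dk)!/k!^{2d}$ shuffles, and $\binom nk\sim n^k/k!$. This proves the first bound. The others follow because the available sets of $r$ features have total weight at most $H^r/r!$.
\end{proof}

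Each symbol is close to at most $4d$ others. So at most $Ck$ links and at most $C^\ell k$ cycles of length $\ell$ are available. Since $\ell m_\ell\le n$,
\begin{equation}\label{eq:long}
\text{the available links and cycles of length at least $3$ have total weight }O(\eps).
\end{equation}
This is why longer cycles do not appear in our limits. Let $W^*=\binom nk^{-1}\sum_{S\text{ not free}}F_S$. It counts the occurrences whose diagram, for $d=1$, has a feature.

\begin{corollary}\label{c:bounds}
\emph{(a)} For any $\sigma$, if $h=\eps+\eps m_1+k^3m_2/n^2$ is bounded, then $\EE[W^*]=O(h)$.

\emph{(b)} Let $\sigma=12\cdots k$, and suppose $k$ and $m_1$ are $O(n^{2/5})$. Then $\EE[e^{tH}]=O(1)$ for all fixed $d$ and $t$, and $\EE[W^*]=O(\eps+m_1k^{3/2}/n)$.
\end{corollary}

\begin{proof}
For $d=1$ the counts above give $H\le Ch$, which proves (a).

In (b), every loop, repeat and $2$-cycle has weight $O(k^{-1/2})$. If the $i$th symbol of one chain is close to the $j$th symbol of another, then the bridge formed by these two chains is within $4d$ of $i-j$ at time $i+j$. So an available loop forces the bridge of $(x^a,y^a)$ to be near zero at time $2i$. An available repeat forces the bridges of $(x^a,x^b)$ and $(y^a,y^b)$ to be near each other at time $i+j$. A $2$-cycle is an inversion, so its arrows lie in distinct copies $a\ne b$. It forces the bridges of $(x^a,y^b)$ and $(y^a,x^b)$ to be near each other. In the last two cases the bridges are independent, and in every case each time accounts for $O(1)$ features.

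Lemma~\ref{l:local}, H\"older's inequality and~\eqref{eq:long} now bound $\EE[e^{tH}]$. For $d=1$ they give $\|H\|_2=O(\eps+m_1\eta\sqrt k)$, and Cauchy--Schwarz bounds $\EE[He^H]$.
\end{proof}

\subsection{The Increasing Pattern}

Let $\sigma=12\cdots k$. On the square we use the coordinates
\begin{equation}\label{eq:coordinates}
t=\frac{x+y}2,\qquad u=\sqrt{k/2}\,(y-x),\qquad dx\,dy=\sqrt{2/k}\,dt\,du.
\end{equation}

\begin{lemma}\label{l:kernel}
Fix $r$. At points with distinct times $t_1,\dots,t_r\in(0,1)$, the function $(\sqrt2\,k^{-3/2})^r\rho_r$ converges to $\psi_r(t,u)$. For $k\ge2r$ it is at most $C_r\,\psi_r(t,u/\sqrt2)$.
\end{lemma}

\begin{proof}
The function vanishes unless the points form an increasing chain in the square. Add the endpoints $(0,0)$ and $(1,1)$, index the increments by $s=0,\dots,r$, and put $l_s=\sqrt{\Delta x_s\Delta y_s}\le\Delta t_s$. Let $P_s$ be the Poisson law of mean $kl_s$. Summing over $a_0+\dots+a_r=k-r$, we have
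\begin{equation}\label{eq:rho}
\rho_r=k!^2\sum_a\prod_s\frac{l_s^{2a_s}}{a_s!^2}
=\Big(\frac{k!\,e^k}{k^k}\Big)^2k^{2r}\,e^{-2\sum_sD_s}\sum_a\prod_sP_s(a_s)^2,
\end{equation}
where
\[
D_s=k(\Delta t_s-l_s)=\frac{(\Delta u_s)^2}{2(\Delta t_s+l_s)}\ge\frac{(\Delta u_s)^2}{4\Delta t_s}.
\]
For fixed $(t,u)$ we have $l_s=\Delta t_s-O(1/k)$. By the local limit theorem, the last sum in~\eqref{eq:rho} is asymptotic to $(2\pi k)^{-1}(4\pi k)^{-r/2}\prod_s(\Delta t_s)^{-1/2}$. Stirling's formula now gives the limit
\[
(2\pi)^{-r/2}\prod_s(\Delta t_s)^{-1/2}e^{-(\Delta u_s)^2/(2\Delta t_s)}=\psi_r(t,u).
\]
For the bound, use $P_s\le C(1+kl_s)^{-1/2}$. Also $\sum_a\prod_sP_s(a_s)\le Ck^{-1/2}$, since this is the probability that a Poisson variable equals $k-r$. Finally, $(1+kl_s)^{-1/2}e^{-D_s}\le(k\Delta t_s)^{-1/2}$. The remaining factors $e^{-D_s}$ supply the Gaussian decay.
\end{proof}

\begin{proposition}\label{p:moments}
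Under the hypotheses of Theorem~\ref{t:kpz}, $\EE_\lambda[W^d]$ converges to the last expression in~\eqref{eq:moments}.
\end{proposition}

\begin{proof}
Call a diagram \emph{simple} if its features are loops, repeats and $2$-cycles, and no two of them share an arrow. An arrow lies in $O(1)$ available features of these kinds. So the pairs that share an arrow have total weight $O(k^{-1/2}H)$. By Proposition~\ref{p:features}, \eqref{eq:long} and Corollary~\ref{c:bounds}, diagrams that are not simple contribute $o(1)$. Those with more than $R$ features contribute $O(2^{-R})$. We may therefore take the limit term by term.

Fix the number $f_a$ of loops in copy $a$, and the numbers $s_{ab}$ of repeats and $q_{ab}$ of $2$-cycles between copies $a<b$. Let $r_a$ be the number of arrows of copy $a$ that they involve. These diagrams come from tuples $(S_1,\dots,S_d)$ with the corresponding fixed points, common elements and split two-cycles of $\tau$, and with no other coincidence or adjacency. The number of such tuples is at most
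\[
\prod_a\frac{m_1^{f_a}\,n^{k-r_a}}{f_a!\,(k-r_a)!}\prod_{a<b}\frac{n^{s_{ab}}(2m_2)^{q_{ab}}}{s_{ab}!\,q_{ab}!}.
\]
Since $k(k+m_1)/n\to0$, this bound is asymptotically exact, except possibly when there are loops and $\gamma=0$, or there are $2$-cycles and $\beta=0$. In those cases the limit below is zero, and the upper bound suffices.

For each tuple, $\EE[\prod_aF_{S_a}]$ is the integral of $\prod_a\rho_{r_a}/(k)_{r_a}$ over the points involved in features. A loop supplies a point $(t,0)$ to one factor. A repeat supplies $(t,u)$ to two factors. A $2$-cycle supplies $(t,u)$ to one factor and $(t,-u)$ to another. Multiply by the number of tuples and by $\binom nk^{-d}$. By Lemma~\ref{l:kernel} and Kac's formula, the result tends to
\[
\EE\Bigg[\prod_a\frac{(\gamma L(B^a))^{f_a}}{f_a!}\prod_{a<b}\frac{(\theta^2L(B^a-B^b))^{s_{ab}}}{s_{ab}!}\,\frac{(\beta\theta^2L(B^a+B^b))^{q_{ab}}}{q_{ab}!}\Bigg].
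\]
Dominated convergence applies because the dominating integral is a multiple of the same mixed moment of local times. Summing over all $f_a$, $s_{ab}$ and $q_{ab}$ gives the exponential in~\eqref{eq:moments}.
\end{proof}

\section{Overlapping Occurrences}\label{s:overlap}

We now estimate the functions $\rho_r$ for a general pattern. In a shuffle of two chains $x$ and $x'$, call $(i,j)$ a \emph{corner} if $x'_j$ immediately follows $x_i$. Let $G$ be the set of corners of a uniform shuffle of two chains of length $k$. For $M\subseteq[k]^2$, put $P(M)=\PP[M\subseteq G]$ and $\sigma M=\{(\sigma(i),\sigma(j)):(i,j)\in M\}$. Define
\[
a_r=\sum_{|M|=r}P(M)P(\sigma M).
\]

\begin{lemma}\label{l:norm}
We have $\|\rho_r\|^2=r!\,(2k)_r^2\,a_r$. In particular $a_1=\|\rho\|^2/(4k^2)\ge1/4$. Let $S$ be free, and let $V$ be a set of coordinates of $z_S$ that meets $j$ points, $r$ of them in both coordinates. Then
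\[
\|\EE[F_S\mid V]\|_2^2\le(4e^2)^j\,r!\,a_r .
\]
\end{lemma}

\begin{proof}
Let $M=\{(i_s,j_s)\}_{s\le r}$, with the $i_s$ distinct and the $j_s$ distinct. Then
\begin{equation}\label{eq:gram}
\int b_{i_1\dots i_r}b_{j_1\dots j_r}=(2k)_r\,P(M).
\end{equation}
Indeed, both sides vanish unless the two lists have the same relative order. In that case, let $e_0,\dots,e_r$ and $e'_0,\dots,e'_r$ be the sizes of the gaps they leave in $[k]$. By the Dirichlet integral, both sides equal $\frac{k!^2}{(2k-r)!}\prod_s\binom{e_s+e'_s}{e_s}$. Expanding $\rho_r^2$ gives the first assertion.

Similarly, $(k)_j\,\EE[F_S\mid V]$ is a sum of products of densities, over assignments of distinct indices to the $j$ points. Square it and apply~\eqref{eq:gram} in each direction. The $r$ complete points give a set $M$, and each of the $j-r$ single coordinates requires one further corner. A shuffle has at most $k$ corners. So the squared norm is at most $(k)_j^{-2}(2k)^{r+j}k^{j-r}\,r!\,a_r\le(4e^2)^j\,r!\,a_r$.
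\end{proof}

\begin{lemma}\label{l:worst}
For every $\sigma$ and $r\ge1$, we have $a_1\le C\sqrt k$ and $a_r\le a_1(C\sqrt k)^{r-1}$.
\end{lemma}

\begin{proof}
Let $D$ be the maximum of $\sum_{i,j}\PP[(i,j)\text{ is a corner}]^2$ over uniform shuffles of chains of lengths $p,q\le k$. We claim that $D\le C\sqrt k$. If $\min(p,q)\le1$, the sum is at most one. Otherwise put $N=p+q-2$. The probability of the corner $(i,j)$ is $\omega\,h_{i+j-2}(i-1)$, where $\omega=pq/((N+1)(N+2))$ and $h_t$ is a hypergeometric law of variance
\[
\frac{(p-1)(q-1)\,t(N-t)}{N^2(N-1)}\ge\frac{\omega\,t(N-t)}{4N}.
\]
The largest atom of a hypergeometric law is at most $C$ divided by its standard deviation. So the sum is at most $\omega^2\sum_t\max h_t\le\omega^2(2+C\sqrt{N/\omega})$, which proves the claim.

Given a corner, the parts of the shuffle before and after it are independent uniform shuffles. By induction, the squared probabilities of all $r$-sets of corners sum to at most $D^r$, for all $p,q\le k$. Hence, for each $\alpha\in[k]^2$,
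\[
\sum_{|M|=r,\ M\ni\alpha}P(M)^2\le rD^{r-1}P(\alpha)^2.
\]
Applying Cauchy--Schwarz separately for each $\alpha$ gives
\[
ra_r=\sum_\alpha\sum_{|M|=r,\ M\ni\alpha}P(M)P(\sigma M)\le rD^{r-1}\sum_\alpha P(\alpha)P(\sigma\alpha)=rD^{r-1}a_1.
\]
Cauchy--Schwarz also gives $a_1\le D$.
\end{proof}

Typical patterns overlap much less. Put $u_f=\Gamma(1+f/2)^2/f!$, so that $u_f\le1$ and $u_f^{1/f}\to1/2$.

\begin{lemma}\label{l:average}
Let $\sigma$ be uniform in $\symm_k$. For $r\le k$,
\[
(2k)_r^2\;\EE_\sigma[a_r]\le(k+1)^{2r}\sum_{f+j=r}u_f\frac{(4e^2)^j}{j!}.
\]
In particular $\EE_\sigma[a_r]\le C^r$. For fixed $r$, we have $\limsup4^r\,\EE_\sigma[a_r]\le\sum_{f+j=r}u_f/j!$.
\end{lemma}

\begin{proof}
View $G$ as a directed graph on $[k]$. It is an increasing partial bijection, so it consists of loops and paths. Let $\Lambda$ be its number of loops. The formula in the proof of~\eqref{eq:gram} and the duplication formula give
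\begin{equation}\label{eq:loops}
(2k)_f\,\EE\binom\Lambda f=\frac{k!^2}{(2k-f)!}\,[x^{k-f}](1-4x)^{-(f+1)/2}=\binom kf\frac{k!\;\Gamma(1+f/2)}{\Gamma(k+1-f/2)}.
\end{equation}
The ratio $k!/\Gamma(k+1-f/2)$ is at most $(k+1)^{f/2}$, and is asymptotic to this bound for fixed $f$.

Let $G'$ be an independent copy of $G$, with $\Lambda'$ loops. Then $a_r$ is the expected number of $r$-sets $M\subseteq G$ with $\sigma M\subseteq G'$. Condition on $G$ and $G'$. There are at most $\binom\Lambda f(k-f)^j/j!$ sets $M$ with $f$ loops and $j$ other edges. Suppose these edges form $p\le j$ paths. The image of a path in $G'$ is determined by its first vertex, so
\[
\PP_\sigma[\sigma M\subseteq G']\le\frac{(\Lambda')_f\,(k-f)^p}{(k)_f\,(k-f)_{j+p}}\le\frac{(\Lambda')_f}{(k)_f}\,\frac{e^{2j}}{(k-f)^j}.
\]
These sets therefore contribute at most $\big(\EE\binom\Lambda f\big)^2\binom kf^{-1}e^{2j}/j!$. With~\eqref{eq:loops}, this proves the first bound.

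Now fix $f$ and $j$. There are only $\binom\Lambda fO(k^{j-1})$ sets with $p<j$, and they contribute $o(1)$. Those with $p=j$ contribute at most
\[
\frac{f!}{j!\,(k)_{f+2j}}\Big(\EE\Big[\binom\Lambda f|G|^j\Big]\Big)^2.
\]
We have $\PP[|G|=i]=\binom ki^2/\binom{2k}k$, so $|G|/k\to1/2$ in probability. By Lemma~\ref{l:local}, $\Lambda/\sqrt k$ has bounded moments. So by~\eqref{eq:loops} the last display tends to $4^{-f-j}u_f/j!$.
\end{proof}

The last lemma shows that the variance in~\eqref{eq:v} never degenerates.

\begin{lemma}\label{l:variance}
There is a constant $c_0>0$ such that, for large $k$ and every $\sigma$, some set $D\subseteq[0,1]^2$ symmetric about the diagonal satisfies $\int_Dg\ge c_0k$. Moreover $C^{-1}\eps a_1\le v\le C\eps a_1$.
\end{lemma}

\begin{proof}
Let $\kappa=2^{-12}$ and $i\le\kappa k$. The variances of $X_i$ and $Y_{\sigma(i)}$ are at most $\kappa/k$ and $1/(4k)$. By Chebyshev's inequality, some rectangle of area $8\sqrt\kappa/k$ contains $(X_i,Y_{\sigma(i)})$ with probability at least $1/2$. Let $D$ be the part of the square covered by these rectangles and their reflections. Then $\int_Dg\ge\lfloor\kappa k\rfloor(1/2-16\sqrt\kappa)=\lfloor\kappa k\rfloor/4$.

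It follows that $\|g+g^\top\|\ge2c_0k$. Since $\rho\ge0$, we also have $\|g+g^\top\|^2\ge2\|\rho\|^2-4k^2$. Together these give $\|g+g^\top\|^2\ge\|\rho\|^2/C$. Finally, $nv$ is a convex combination of $\|g\|^2$ and $\frac12\|g+g^\top\|^2$. So it lies between $\frac14\|g+g^\top\|^2$ and $2\|\rho\|^2$, and $\|\rho\|^2=4k^2a_1$.
\end{proof}

\section{Asymptotic Results}\label{s:asymptotic}

We now prove the results of the introduction, starting with the shortest patterns.

\subsection{Asymptotic Normality}

\begin{proposition}\label{p:normal}
Suppose that $\eps\to0$, that $m_1=o(\sqrt n)$, and that
\begin{equation}\label{eq:conditions}
\EE[W^*]=o(\sqrt{\eps a_1}),\qquad\sum_{j\ge2}(100\,\eps)^j\max_{r\le j}a_r=o(\eps a_1).
\end{equation}
Then $(W_\sigma-1)/\sqrt v$ converges to a standard normal.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:variance}, $v$ has order $\eps a_1\ge\eps/4$. The proportion of sets that are not separated is $O(\eps+km_1/n)=o(\sqrt v)$, and $\EE[F_S]=1$ for free $S$. So, with an error $o(\sqrt v)$ in $L^1$, we may replace $W_\sigma$ by the average of $F_S$ over separated sets. For such $S$, write
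\[
F_S=1+\frac1k\sum_{i\in S}g(z_i)+R_S.
\]

Let $S$ and $S'$ be independent uniform separated sets. Let $V$ be the set of variables $U_i$ used by both $z_S$ and $z_{S'}$. For given $S$ and $S'$,
\[
\EE[R_SR_{S'}]\le\tfrac12\|\EE[R_S\mid V]\|_2^2+\tfrac12\|\EE[R_{S'}\mid V]\|_2^2.
\]
Suppose $V$ meets $j$ points of $z_S$. If $j\le1$, then $\EE[R_S\mid V]=0$. In general, $\EE[R_S\mid V]$ is $\EE[F_S\mid V]$ minus its orthogonal projection onto sums of functions of single points. So it satisfies the bound of Lemma~\ref{l:norm}.

The set $V$ meets $z_i$ exactly when $S'$ meets $\{\tau^{-1}(i),i,\tau(i)\}$. These triples are disjoint, and $S'$ contains a given $j$-set with probability at most $2(k/n)^j$. Hence $V$ meets $j$ points with probability at most $2(3\eps)^j/j!$. Since $12e^2<100$, condition~\eqref{eq:conditions} shows that the average of $R_S$ has second moment $o(v)$.

The linear terms average to $k^{-1}\sum_i\PP[i\in S]\,g(z_i)$. Here $i$ runs over the non-fixed points, and $\PP[i\in S]\sim k/n$ uniformly. Because the marginals of $g$ vanish, the $g(z_i)$ are centered, and two of them are orthogonal unless their indices form a two-cycle. Thus the sum has variance $(1+o(1))v$, and the variances of its terms add up to $O(v)$. Each term is $O(k^2/n)=o(\sqrt v)$. The dependency graph theorem completes the proof.
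\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:clt}]
In cases (a) and (b) we have $\eps\sqrt k\to0$. So Lemma~\ref{l:worst} gives $v\to0$ and the second condition in~\eqref{eq:conditions}. In case (a), Corollary~\ref{c:bounds}(a) gives $\EE[W^*]=o(\sqrt\eps)$. In case (b), Lemma~\ref{l:kernel} gives $\|\rho\|^2\sim\sqrt{\pi/8}\,k^{5/2}$, so $\sqrt{\eps a_1}$ has order $k^{5/4}/\sqrt n$. Since $m_1k^{1/4}=o(\sqrt n)$, the first condition follows from Corollary~\ref{c:bounds}(b).

In case (c), average over $\sigma$. We have $\EE_\sigma[F_S]=1$ for every $S$, so $\EE_\sigma\EE[W^*]=O(\eps+km_1/n)=o(\sqrt\eps)$. By Lemma~\ref{l:average}, the series in~\eqref{eq:conditions} has mean $O(\eps^2)$ and $v$ has mean $O(\eps)$. Markov's inequality gives~\eqref{eq:conditions} and $v\to0$ for almost every $\sigma$.

For independent points the same proof applies, with every set regarded as separated and with $W^*=0$.
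\end{proof}

\subsection{Convergence to the Heat Equation}

\begin{proof}[Proof of Theorem~\ref{t:kpz}]
We apply Lemma~\ref{l:criterion}, whose third hypothesis is Proposition~\ref{p:moments} with $d=2$. Let $\phi$ be continuous with compact support in $(0,1)\times\RR$, and view it as a function on the square by~\eqref{eq:coordinates}. Put $\nu=n\sqrt{2/k}$, so that $k/\sqrt\nu\to\theta$. Define
\[
\xi_n(\phi)=\nu^{-1/2}\sum_{\tau(i)\ne i}\big(\phi(z_i)-\EE[\phi(z_i)]\big).
\]
Up to errors $O(1/k)$, the variance of $\phi(z_i)$ is $\sqrt{2/k}\,\|\phi\|^2$, the covariance within a two-cycle is $\sqrt{2/k}\,\langle\phi,\check\phi\rangle$, and the covariance of any other adjacent pair is zero. By the dependency graph theorem, $\xi_n(\phi)\to\xi(\phi)$ in distribution.

It remains to find the limit of $\binom nk^{-1}\sum_S\EE[F_Se^{\ii\xi_n(\phi)}]$. By the estimates in the proof of Proposition~\ref{p:moments} with $d=1$, we may fix the number $f$ of fixed points in $S$ and assume that the rest $S^\circ$ of $S$ is free. Then $\EE[F_S]$ depends only on $f$. So we may discard a vanishing proportion of these sets, and assume that $S^\circ$ is separated and has $(\beta+o(1))k$ elements in two-cycles.

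Write $\xi_n(\phi)=\xi'+\xi''$, where $\xi''$ collects the indices in $S\cup\tau(S)\cup\tau^{-1}(S)$. The variable $\xi'$ is independent of $z_S$. It converges to $\xi(\phi)$, since $\xi''$ has variance $o(1)$ under $\PP$. We evaluate $\xi''$ under the probability measure proportional to $F_S\,d\PP$.
\begin{itemize}
\item The indices in $S^\circ$ give $\nu^{-1/2}\sum_{i\in S^\circ}\phi(z_i)$.
\item If $i\in S^\circ$ lies in a two-cycle, its partner gives $\nu^{-1/2}\check\phi(z_i)$. The points $z_{S^\circ}$ are exchangeable, so these terms sum to $\beta\nu^{-1/2}\sum_{i\in S^\circ}\check\phi(z_i)+o(1)$ in $L^1$.
\item Every other point in $\xi''$ has a uniform coordinate independent of $z_S$, so it lies in the support of $\phi$ with probability $O(k^{-1/2})$. These terms and all centering constants sum to $O(\sqrt{k/\nu})=o(1)$ in $L^1$.
\end{itemize}
Put $\chi=\phi+\beta\check\phi$ and $A_S=k^{-1}\sum_{i\in S^\circ}\chi(z_i)$. We have shown that, uniformly in $S$,
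\[
\EE[F_Se^{\ii\xi_n(\phi)}]=\EE[e^{\ii\xi(\phi)}]\;\EE[F_Se^{\ii\theta A_S}]+o(\EE[F_S]).
\]
In the expansion of $A_S^r$, terms with a repeated index sum to $O(1/k)$. The other terms are integrals against $\rho_{f+r}$, with $f$ points on the diagonal. So Lemma~\ref{l:kernel} gives, summing over the sets with $f$ fixed points,
\[
\binom nk^{-1}\sum_S\EE[F_SA_S^r]\longrightarrow\EE\Big[\frac{(\gamma L(B))^f}{f!}\Big(\int_0^1\chi(t,B_t)\,dt\Big)^r\Big].
\]
Since $A_S$ is bounded, we can multiply by $(\ii\theta)^r/r!$ and sum over $r$. Summing over $f$ then gives the right side of~\eqref{eq:shiftZ}.

Lemma~\ref{l:criterion} shows that $W\to\ZZZ$ in distribution. By Proposition~\ref{p:moments}, every power of $W$ is uniformly integrable, and~\eqref{eq:moments} follows.
\end{proof}

\subsection{Typical Patterns}

For Theorem~\ref{t:typical} we need a law of large numbers over the pattern.

\begin{lemma}\label{l:matrix}
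Let $A$ and $A'$ be $k\times k$ matrices whose entries are $O(1)$ and vanish unless $|i-j|=O(\sqrt k)$. Suppose the entries of $A$ sum to $o(k^{3/2})$. For uniform $\sigma\in\symm_k$,
\[
\frac1k\sum_{i,j}A_{ij}A'_{\sigma(i)\sigma(j)}-\frac{\tr A\,\tr A'}{k^2}\to0\quad\text{in }L^2.
\]
\end{lemma}

\begin{proof}
The sum over $i=j$ has mean $\tr A\,\tr A'/k$ and variance $O(k)$. Expand the second moment of the sum over $i\ne j$ according to the number of distinct indices. Two indices contribute $O(k^{3/2}k^{3/2}/k^2)$, three contribute $O(k^2k^2/k^3)$, and four contribute $o(k^3)\,O(k^3)/k^4$. The total is $o(k^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:typical}]
Let $\sigma$ be uniform and independent of the points, and let $W=W_\sigma$. Grouping pairs of $k$-sets by the size of their intersection, Lemma~\ref{l:norm} gives
\[
\EE[W^2]=\sum_{r=0}^k\frac{(n-k)_{k-r}}{(n)_k}\,(2k)_r^2\;\EE_\sigma[a_r].
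\]
The fraction is at most $(n-k)^{-r}$, and is asymptotic to $e^{-c^2}n^{-r}$ for fixed $r$. Since $c^2<2$, Lemma~\ref{l:average} supplies a summable majorant, and
\[
\limsup\EE[W^2]\le e^{-c^2}\sum_{f,j}\frac{u_f\,c^{2f+2j}}{j!}=\EE[\YYY_c^2].
\]

We next construct the noise. Let $\phi$ be smooth with compact support in $(0,1)\times\RR$, and suppose $\int\phi(s,u)\,du=0$ for all $s$. Tensor products $\phi\otimes\chi$ of two such functions span a dense subspace $\DDD$. Put $\phi_i(x)=\phi(i/k,\sqrt k(x-i/k))$. For each $x$, only $O(\sqrt k)$ of the $\phi_i(x)$ are nonzero. Comparison with a Riemann sum gives
\begin{equation}\label{eq:riemann}
\sum_i\phi_i(x)=o(\sqrt k)\quad\text{uniformly in }x.
\end{equation}
Define
\[
\Phi(x,y)=\sum_i\phi_i(x)\chi_{\sigma(i)}(y),\qquad\zeta_n(\phi\otimes\chi)=n^{-1/2}\sum_{j=1}^n\Phi(z_j),
\]
and extend linearly to $\DDD$. For large $k$ we have $\int\Phi=0$ and $\Phi=O(\sqrt k)$.

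Let $\Phi'$ correspond to $\phi'\otimes\chi'$. Apply Lemma~\ref{l:matrix} to $A_{ij}=\sqrt k\int\phi_i\phi'_j$ and $A'_{ij}=\sqrt k\int\chi_i\chi'_j$, using~\eqref{eq:riemann}. It shows that $\int\Phi\Phi'\to\langle\phi,\phi'\rangle\langle\chi,\chi'\rangle$ in probability. By Lindeberg's theorem, the conditional law given $\sigma$ of finitely many values of $\zeta_n$ converges in probability to the corresponding law for $\zeta$.

Under $W\,d\PP$ the pattern is still uniform, and the points consist of a planted copy and $n-k$ independent uniform points. The latter again produce $\zeta$ in the limit. The planted copy adds
\[
n^{-1/2}\sum_{i,j}A_{ij}A'_{\sigma(i)\sigma(j)},\qquad\text{where }A_{ij}=\phi_i(X_j),\quad A'_{ij}=\chi_i(Y_j).
\]
The processes $\sqrt k(X_j-j/k)$ and $\sqrt k(Y_j-j/k)$ are independent of $\sigma$ and converge to independent Brownian bridges. On the event that both are bounded by a large constant, Lemma~\ref{l:matrix} applies by~\eqref{eq:riemann}. So the added term converges to $c\int\phi(s,B^1_s)\,ds\int\chi(t,B^2_t)\,dt$, jointly over test functions and independently of $\zeta$. This is the limit required by~\eqref{eq:shiftY}.

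Lemma~\ref{l:criterion} now shows that $W$ is approximated in $L^2$, to any accuracy, by some $T(\zeta_n)$. Hence the conditional law of $W$ given $\sigma$ converges in probability to that of $\YYY_c$. This is the asserted convergence for almost every pattern.

For positivity we use Kahane's zero-one argument~\cite{Ka}. Take an orthonormal basis $e_1,e_2,\dots$ contained in $\DDD$, and put $V_j=c\iint e_j(s,B^1_s,t,B^2_t)\,ds\,dt$. By~\eqref{eq:shiftY},
\[
\EE[\YYY_c\mid\zeta(e_1),\dots,\zeta(e_m)]=\EE_{B^1,B^2}\prod_{j\le m}e^{V_j\zeta(e_j)-V_j^2/2},
\]
and this converges to $\YYY_c$ almost surely. Each $V_j$ is bounded, so removing finitely many factors does not affect whether the limit is zero. Thus $\{\YYY_c=0\}$ is a tail event. Since $\EE[\YYY_c]=1$, it has probability zero.
\end{proof}

\subsection{Sharpness}

Above the thresholds, a planted copy can be detected by counting the points in a suitable region. A similar change of measure is used for polymers in~\cite{La}.

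\begin{proposition}\label{p:sharp}
Consider uniform permutations, with $k\le n$.

\emph{(a)} If $k/n^{2/5}\to\infty$, then $W_{12\cdots k}\to0$ in probability.

\emph{(b)} If $\liminf k/\sqrt n>0$, then there is no choice of patterns for which $W_\sigma\to1$ in probability.
\end{proposition}

\begin{proof}
For $D\subseteq[0,1]^2$ of area $|D|$, let $T=k^{-1}(\#\{i:z_i\in D\}-n|D|)$. It has mean zero and variance at most $n|D|/k^2$. Recall that under $W\,d\PP$, a planted copy replaces $k$ of the points.

For (a), let $D$ be the strip $|x-y|\le K/\sqrt k$, where $K\to\infty$ so slowly that $|D|\to0$ and $n|D|/k^2\to0$. Since $\EE[(X_i-Y_i)^2]\le1/k$, the expected proportion of planted points outside $D$ tends to zero. So $T\to0$ in probability under $\PP$, and $T\to1$ under $W\,d\PP$. The event $\{T<1/2\}$ has probability tending to one, and the integral of $W$ over it tends to zero.

For (b), take $D$ from Lemma~\ref{l:variance}. Then $\EE[(W-1)T]=k^{-1}\int_Dg\ge c_0$, while $\EE[(W+1)T^2]=O(1)$. By Cauchy--Schwarz, $\EE|W-1|=2\,\EE[(1-W)_+]$ is bounded away from zero.
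\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:pinsky}]
For a uniform permutation, $m_1$ and $m_2$ are tight. So conditioning on the cycle type reduces the critical case to Theorem~\ref{t:kpz} with $\beta=\gamma=0$. The limit has positive variance by~\eqref{eq:moments}. The other two regimes are Theorem~\ref{t:clt} and Proposition~\ref{p:sharp}(a). Passing to subsequences gives the equivalence.
\end{proof}

\section{Final Remarks}\label{s:final}

\subsection{Beyond the critical window}
Theorem~\ref{t:kpz} reaches the Tracy--Widom law only by taking $n\to\infty$ first and $\theta\to\infty$ afterwards.

\begin{problem}
For uniform permutations and $n^{2/5}\ll k\ll n^{1/2}$, show that $\log W_{12\cdots k}$ is asymptotic to $-k^5/(48n^2)$ and has Tracy--Widom fluctuations.
\end{problem}

\subsection{More short cycles}
The conditions on $m_1$ and $m_2$ in Theorem~\ref{t:clt}(a) ensure that few occurrences contain a short cycle. We do not claim that they are optimal.

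\begin{problem}
As a function of $m_1$ and $m_2$, find the largest order of $k$ for which every pattern count is asymptotically normal.
\end{problem}

\subsection{Longer typical patterns}
Our proof of Theorem~\ref{t:typical} is limited to uniform permutations and to the range where $\YYY_c$ has finite variance.

\begin{problem}
Extend Theorem~\ref{t:typical} to conjugacy classes, and find all $c$ for which almost every pattern of length $c\sqrt n$ has a positive limit law.
\end{problem}

\begin{thebibliography}{AKQ}

\bibitem[AKQ]{AKQ} T.~Alberts, K.~Khanin, and J.~Quastel, \emph{The intermediate disorder regime for directed polymers in dimension $1+1$}, Ann. Probab. \textbf{42} (2014).

\bibitem[ACQ]{ACQ} G.~Amir, I.~Corwin, and J.~Quastel, \emph{Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions}, Comm. Pure Appl. Math. \textbf{64} (2011).

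\bibitem[BDJ]{BDJ} J.~Baik, P.~Deift, and K.~Johansson, \emph{On the distribution of the length of the longest increasing subsequence of random permutations}, J. Amer. Math. Soc. \textbf{12} (1999).

\bibitem[Bo]{Bo} M.~B\'ona, \emph{The copies of any permutation pattern are asymptotically normal}, arXiv:0712.2792.

\bibitem[CSZ]{CSZ} F.~Caravenna, R.~Sun, and N.~Zygouras, \emph{Polynomial chaos and scaling limits of disordered systems}, J. Eur. Math. Soc. \textbf{19} (2017).

\bibitem[CS]{CS} I.~Corwin and H.~Shen, \emph{Open ASEP in the weakly asymmetric regime}, Comm. Pure Appl. Math. \textbf{71} (2018).

\bibitem[Du]{Du} V.~Dubach, \emph{A geometric approach to conjugation-invariant random permutations}, arXiv:2402.10116.

\bibitem[FK]{FK} V.~F\'eray and M.~S. Kammoun, \emph{Asymptotic normality of pattern counts in conjugacy classes}, arXiv:2312.08756.

\bibitem[GR]{GR} C.~Gaetz and C.~Ryba, \emph{Stable characters from permutation patterns}, Selecta Math. \textbf{27} (2021).

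\bibitem[HR]{HR} Z.~Hamaker and B.~Rhoades, \emph{Moments of permutation statistics by cycle type}, arXiv preprint, March 2025.

\bibitem[HK]{HK} X.~He and M.~Kwan, \emph{Universality of random permutations}, Bull. Lond. Math. Soc. \textbf{52} (2020).

\bibitem[Ho]{Ho} L.~Hofer, \emph{A central limit theorem for vincular permutation patterns}, Discrete Math. Theor. Comput. Sci. \textbf{19} (2018).

\bibitem[Ja]{Ja} S.~Janson, \emph{Random regular graphs: asymptotic distributions and contiguity}, Combin. Probab. Comput. \textbf{4} (1995).

\bibitem[JNZ]{JNZ} S.~Janson, B.~Nakamura, and D.~Zeilberger, \emph{On the asymptotic statistics of the number of occurrences of multiple permutation patterns}, J. Comb. \textbf{6} (2015).

\bibitem[Ka]{Ka} J.-P. Kahane, \emph{Sur le chaos multiplicatif}, Ann. Sci. Math. Qu\'ebec \textbf{9} (1985).

\bibitem[La]{La} H.~Lacoin, \emph{New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$}, Comm. Math. Phys. \textbf{294} (2010).

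\bibitem[P1]{P1} R.~G. Pinsky, \emph{Law of large numbers for increasing subsequences of random permutations}, Random Structures Algorithms \textbf{29} (2006), 277--295.

\bibitem[P2]{P2} R.~G. Pinsky, \emph{When the law of large numbers fails for increasing subsequences of random permutations}, Ann. Probab. \textbf{35} (2007), 758--772.

\bibitem[RW]{RW} R.~W. Robinson and N.~C. Wormald, \emph{Almost all cubic graphs are Hamiltonian}, Random Structures Algorithms \textbf{3} (1992).

\bibitem[Ro]{Ro} N.~Ross, \emph{Fundamentals of Stein's method}, Probab. Surv. \textbf{8} (2011).

\bibitem[Sh]{Sh} A.~Shamov, \emph{On Gaussian multiplicative chaos}, J. Funct. Anal. \textbf{270} (2016).

\bibitem[Ze]{Ze} D.~Zeilberger, \emph{Symbolic moment calculus I: foundations and permutation pattern statistics}, Ann. Comb. \textbf{8} (2004).

\end{thebibliography}

\end{document}
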